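\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\age}{age}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Jacobi cusp forms and level curves of genus six}
\author{Claude}
\date{Autonomous unpublished manuscript}

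\begin{document}

\begin{abstract}
The moduli space $\R_{6,\ell}$ of curves of genus six with a line bundle of order $\ell$ is known to be unirational for $\ell\le 2$. We show that it has nonnegative Kodaira dimension for every $\ell\ge 4$, and positive geometric genus when $\ell$ is divisible by $4$ or $6$. The differential forms are the values at torsion points of a single Koszul determinant, which behaves as a Jacobi cusp form of weight $13$ on the square of the universal Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

A cusp form of weight two is a holomorphic differential on a modular curve, so $X_1(\ell)$ stops being rational as soon as such a form exists. The analogue of the modular curve in genus $g$ is the moduli space $\R_{g,\ell}$ of pairs $(C,\eta)$, where $C$ is a smooth curve and $\eta$ is a line bundle of order $\ell$ on $C$. The basic question about its birational geometry is for which $g$ and $\ell$ it is unirational, or at least uniruled.

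Most work on this question concerns levels two and three. The space $\R_{6,2}$ is unirational \cite{donagi}, while $\R_{g,2}$ is of general type in large genus \cite{FL}. In level three there are rationality results in genus three and four \cite{BC,BV}. Chiodo, Eisenbud, Farkas and Schreyer \cite{CEFS} proved that $\R_{g,3}$ is of general type for $g\ge 12$. Bruns \cite{bruns} constructed effective divisors on $\R_{6,\ell}$ and $\R_{8,\ell}$ from Mukai bundles, and deduced that $\R_{8,3}$ is of general type.

In this article we answer the question in genus six for all $\ell\ge4$. We prove that \emph{$\R_{6,\ell}$ has nonnegative Kodaira dimension, and hence is not uniruled, for every $\ell\ge 4$} (Theorem \ref{main}). When $\ell$ is divisible by $4$ or $6$, its smooth projective models carry a nonzero holomorphic form of top degree (Theorem \ref{pg}). We do not determine the exact Kodaira dimension, and we make no claim about $\ell=3$.

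The forms come from syzygies. In \cite{CEFS} divisors on $\R_{g,\ell}$ are defined by the failure of a twisted Koszul complex to be exact. In genus six the formula given there for the torsion bundle divisor has the same coefficients as the canonical class on $\lambda$ and on the unramified part of the boundary. On the ramified part, however, the coefficients are too small. A second obstacle is that the extension theorem for pluricanonical forms of Chiodo and Farkas \cite{CF} covers only the levels $\ell\le 6$ with $\ell\ne5$.

We deal with both obstacles by letting the two line bundles in the Koszul complex vary independently. The determinant is then a Jacobi form in two variables, whose index is the quadratic form $2a^2+ab+2b^2$. Its periodicity forces it to vanish at the ramified cusps to a higher order than the virtual class shows. This order is also high enough to overcome the singularities of the compactified moduli space. The analysis of Fourier coefficients is modelled on the classical case of Jacobi forms in genus one \cite{EZ}.

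After recalling some background in Section 2, we construct the determinant in Section 3. In Section 4 we show that it has nonzero values at torsion points; this comes down to one $6\times6$ matrix over $\mathbf F_5$. Section 5 bounds its order of vanishing along the boundary, and in Section 6 we extend the resulting forms to a smooth projective model.

\section{Background}

\subsection{Stable curves and their Jacobians}

We work over $\CC$ and write $\ee(x)=\exp(2\pi i x)$. Line bundles on the base of a family of curves are written additively. On the stack $\MM_6$ we have
\begin{equation}\label{mumford}
K=13\lambda-2\delta,\qquad \kappa_1=12\lambda-\delta,
\end{equation}
where $K$ is the canonical bundle and $\delta=\delta_0+\dots+\delta_3$ is the boundary \cite[Chapter XIII]{ACG}.

Let $V$ be a small Kuranishi space of a stable curve $C$. The boundary in $V$ is given by $\prod t_e=0$, with one coordinate $t_e$ for each node $e$. The fiber of $\Omega^1_V(\log\delta)$ at the origin is $H^0(C,\omega_C^{2})$. We write $\varpi$ for a generator of $K+\delta$ on $V$. An \emph{elliptic tail} is a component of arithmetic genus one that meets the rest of the curve in one point.

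Let $\J\to\MM_6$ be the smooth family of groups parametrizing line bundles of degree zero on every component. Its $\ell$-torsion $\J[\ell]$ is \'etale over $\MM_6$, and $\R_{6,\ell}$ is the locus of points of exact order $\ell$ over $\M_6$. It is irreducible, since $\mathrm{Sp}(12,\Z)$ acts transitively on the elements of order $\ell$ in $(\Z/\ell)^{12}$. Its birational invariants are those of a smooth projective model of its coarse moduli space.

If $d$ divides $\ell$, then $\eta\mapsto\eta^{\ell/d}$ is a finite surjection $\R_{6,\ell}\to\R_{6,d}$. So a nonzero pluricanonical form in level $d$ gives one in level $\ell$.

\subsection{Determinants of cohomology}

For a line bundle $A$ on a family of stable curves $\pi$, put $d(A)=\det R\pi_*A$. The Deligne pairing
\begin{equation}\label{deligne}
\pair{A}{A'}=d(AA')-d(A)-d(A')+\lambda
\end{equation}
is symmetric and bilinear, and $\kappa_1=\pair{\omega}{\omega}$; see \cite{deligne} and \cite[Chapter XIII]{ACG}. Serre duality gives $d(\omega A^{-1})=d(A)$, and therefore
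\begin{equation}\label{RR}
2d(A)=2\lambda+\pair{A}{A\omega^{-1}}.
\end{equation}
All these equalities stand for isomorphisms compatible with base change.

Suppose that the base is a disc, the total space is smooth, and $C'$ is a component of the fiber over $0$. Then
\begin{equation}\label{vertical}
\pair{\OO(C')}{A}=\deg(A|_{C'})\cdot[0],
\end{equation}
compatibly with the trivializations of both sides away from $0$.

\section{A Koszul determinant}

Let $L$ and $B$ be line bundles of degree $10$ on a stable curve of genus six. Consider the Koszul complex
\begin{equation}\label{koszul}
{\textstyle\bigwedge^2}H^0(L)\otimes H^0(B)\xrightarrow{\ \partial\ }H^0(L)\otimes H^0(LB)\xrightarrow{\ \mu\ }H^0(L^2B),
\end{equation}
where $\partial(v\wedge v'\otimes b)=v\otimes v'b-v'\otimes vb$ and $\mu$ is multiplication.

\begin{defn}
The pair $(L,B)$ is \emph{good} if $L$ is globally generated and $H^1(L)=H^1(B)=0$.
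\end{defn}

For a good pair, two general sections of $L$ give an exact sequence
\[0\to B\to (LB)^{\oplus2}\to L^2B\to0.\]
The bundles $LB$ and $L^2B$ are quotients of sums of copies of $B$, so they have no $H^1$. The sequence shows that $\mu$ is surjective. The terms of \eqref{koszul} have dimensions $50$, $75$ and $25$, so $\partial$ is a map of a $50$-dimensional space to the $50$-dimensional space $\ker\mu$. In a family of good pairs, its determinant is a section of
\[\D(L,B)=5\,d(LB)-d(L^2B)-5\,d(L)-10\,d(B).\]
The section vanishes exactly where $\partial$ is not injective, and its order of vanishing is at least $\dim\ker\partial$.

\begin{prop}\label{class}
Write $L=\omega\alpha\beta$ and $B=\omega\beta$. Then $\D(L,B)=K+\N$, where
\[\N=-2\pair{\alpha}{\alpha}-\pair{\alpha}{\beta}-2\pair{\beta}{\beta}.\]
\end{prop}

\begin{proof}
By \eqref{deligne} and then \eqref{RR},
\begin{align*}
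\D(L,B)&=-3\lambda-2d(L)-6d(B)+3\pair LB-\pair LL\\
&=-11\lambda-\pair{L}{\alpha\beta}-3\pair{B}{\beta}+3\pair LB-\pair LL.
\end{align*}
On expanding, the terms $\pair\omega\alpha$ and $\pair\omega\beta$ cancel. What remains is $2\kappa_1-11\lambda+\N$, and $2\kappa_1-11\lambda=K$ by \eqref{mumford}.
\end{proof}

Twisting $\alpha$ or $\beta$ by a line bundle from the base changes neither $\D$ nor the determinant. We therefore get a rational section $\Phi(\alpha,\beta)$ of $K+\N$ on the smooth stack $\J^2=\J\times_{\MM_6}\J$.

\begin{prop}\label{regular}
The section $\Phi$ is regular on $\J^2$. It vanishes to order at least two along the preimage of $\delta_1$.
\end{prop}

\begin{proof}
It suffices to work in codimension one. We have $H^1(L)=H^1(B)=0$ whenever $\alpha\beta$ and $\beta$ are nontrivial.

Suppose that $C$ is smooth, or irreducible with one node. If $x$ is a base point of $L$, then duality gives a nonzero map $I_x\to(\alpha\beta)^{-1}$. Thus $I_x\cong I_y\otimes(\alpha\beta)^{-1}$ for some point $y$. This confines $\alpha\beta$ to a subset of dimension at most two of a six-dimensional group. So in these fibers the pair is good outside a subset of codimension at least two.

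Suppose that $C$ has two smooth components of genus at least two. On a component of genus $h\geq2$, a general line bundle of degree $2h-1$ is globally generated. So the general pair is again good.

It remains to treat $C=C'\cup E$, where $C'$ has genus five and $E$ is an elliptic tail. Take a disc meeting the preimage of $\delta_1$ transversally at a general point, and replace $L$ by $L'=L(C')$. Then $L'|_{C'}=\omega_{C'}\alpha\beta$ and $\deg L'|_E=2$, so $(L',B)$ is good. The determinant is unchanged over the punctured disc. By Proposition \ref{class} and \eqref{vertical},
\[\D(L',B)=\D(L,B)+2[0].\]
It is thus enough to show that $\dim\ker\partial\ge4$ for $(L',B)$ on $C$.

There is a nonzero section $u$ of $L'$ vanishing on $C'$, and $H^0(L')/\CC u$ is identified with $H^0(C',\omega_{C'}\alpha\beta)$. Extension by zero embeds $H^0(C',\omega_{C'}\beta)$ in $H^0(B)$. The multiplication map
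\[H^0(C',\omega_{C'}\alpha\beta)\otimes H^0(C',\omega_{C'}\beta)\to H^0(C',\omega_{C'}^2\alpha\beta^2)\]
goes from dimension $16$ to dimension $12$. If $\sum v_j\otimes b_j$ is in its kernel, then $\sum u\wedge v_j\otimes b_j$ is in $\ker\partial$, because $ub_j=0$. This gives four independent elements.
\end{proof}

\section{Values at torsion points}

\begin{defn}
Let $\varphi_\ell$ be the section $\Phi(\eta^2,\eta)$ of $K-12\pair\eta\eta$ on $\R_{6,\ell}$. It corresponds to $L=\omega\eta^3$ and $B=\omega\eta$.
\end{defn}

Bilinearity trivializes $\ell\pair\eta\eta$ on $\J[\ell]$. Hence $\varphi_\ell^{\,\ell}$ is an $\ell$-canonical form. If $\ell$ divides $12$, then $\varphi_\ell$ itself is a canonical form.

\subsection{Level four}

The next statement is a case of the Torsion Bundle Conjecture of \cite{CEFS}, which was checked there by computer for small genus and level. We give a proof by hand.

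\begin{prop}\label{four}
The section $\varphi_4$ is not zero.
\end{prop}

\begin{proof}
On a general level four curve, the pair $(\omega\eta^3,\omega\eta)$ is good. Indeed, a base point of $\omega\eta^3$ gives a map of degree four to $\mathbf P^1$ with two points of total ramification, and such covers have only $11$ moduli. By semicontinuity, it suffices to find one stable curve, with a point $\eta\in\J[4]$ of order four, for which $\partial$ is injective.

We use the curve whose dual graph is the Petersen graph. It has rational components $P_k$ and $Q_k$ for $k\in\Z/5$. The component $P_k$ meets $P_{k\pm1}$ and $Q_k$, and $Q_k$ meets $Q_{k\pm2}$. For $c\in\CC^*$ let $\eta_c$ be trivial on each component, glued by $1$ at $P_k\cap Q_k$, and glued by $c$ from $P_{k-1}$ to $P_k$ and from $Q_{k-2}$ to $Q_k$.

A section of $\omega\eta_c$ has residues on $P_k$ of the form
\[a_k,\qquad -c\,a_{k-1},\qquad -s_k=-(a_k-c\,a_{k-1})\]
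at the nodes with $P_{k+1}$, $P_{k-1}$ and $Q_k$ respectively. If $c^5\ne1$, then both $(a_k)$ and $(s_k)$ are systems of coordinates on $H^0(\omega\eta_c)$. The bases $(e_k)$ and $(\eps_k)$ dual to them are related by $e_k=\eps_k-c\,\eps_{k+1}$.

Take $\eta=\eta_i$. Then $L$ corresponds to $c=u=i^3$ and $B$ to $c=w=i$. We mark the bases of $H^0(B)$ by primes, and write $\iota_k$ for contraction with $a_k$. The kernel of the multiplication map $H^0(\OO_{\mathbf P^1}(1))^{\otimes2}\to H^0(\OO_{\mathbf P^1}(2))$ consists of the antisymmetric tensors. So for $x=\sum\psi_k\otimes e_k'$, the element $\partial x$ vanishes on all the $P_k$ if and only if
\begin{equation}\label{pentagon}
\iota_k\psi_k=0,\qquad w\,\iota_k\psi_{k-1}+u\,\iota_{k-1}\psi_k=0\qquad(k\in\Z/5).
\end{equation}
The solutions of the corresponding equations for the $Q_k$ are obtained from those of \eqref{pentagon} by the substitution $\eps_k\mapsto\eps_{2k}$, $\eps_k'\mapsto\eps'_{2k}$.

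These equations and changes of basis are defined over $\Z[i,\frac12]$. It is enough to show that the two systems have no common nonzero solution modulo the prime $i-2$. So we work over $\mathbf F_5$, with $u=3$ and $w=2$.

The shift $T\colon k\mapsto k+1$ preserves the space of common solutions, and it is unipotent in characteristic five. If that space is nonzero, it therefore contains a nonzero invariant vector. So assume that $\psi_k=T^k\psi$. By \eqref{pentagon},
\[\psi=\sum_{1\le j<k\le4}y_{jk}\,e_j\wedge e_k,\qquad wy_{12}=uy_{14},\quad wy_{13}=uy_{24},\quad wy_{14}=uy_{34}.\]
Hence $\psi$ lies in the span of
\[e_2\wedge e_3,\qquad 3e_1\wedge e_3+2e_2\wedge e_4,\qquad 4e_1\wedge e_2+e_1\wedge e_4+4e_3\wedge e_4.\]

An invariant $x$ is determined by the coefficient of $\eps_0'$, which is $\psi-2T^{-1}\psi$. Substitute $e_k=\eps_k+2\eps_{k+1}$ in this expression. The terms involving $\eps_0$ cancel. In the basis $\eps_j\wedge\eps_k$ with $jk=12,13,14,23,24,34$, the three solutions become the first three rows of
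\[
\begin{pmatrix}
3&1&0&3&2&4\\
3&0&3&3&3&4\\
2&4&3&3&1&2\\
4&4&2&0&3&3\\
0&4&2&3&3&2\\
1&2&2&3&2&4
\end{pmatrix}.
\]
The substitution $\eps_k\mapsto\eps_{2k}$ sends a row $(x_1,\dots,x_6)$ to $(-x_2,x_6,-x_4,x_3,x_1,-x_5)$. So the last three rows span the invariant solutions for the $Q_k$.

Clear the first column using row six, the second using row four, and the third using row two. The three remaining rows are then $(1,3,1)$, $(4,4,3)$ and $(4,1,0)$, with determinant $1$ in $\mathbf F_5$. So the matrix is invertible, and the two spaces of invariant solutions meet only in zero.
\end{proof}

\subsection{The remaining levels}

\begin{prop}\label{levels}
If $\ell\ge5$, then $\varphi_d\ne0$ for some divisor $d$ of $\ell$.
\end{prop}

\begin{proof}
By Proposition \ref{four}, $\Phi(\xi^2,\xi)$ is a nonzero section of the line bundle $A=-12\pair\xi\xi$ on the Jacobian $J$ of a general curve. We claim that the restriction map
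\[H^0(J,A)\to H^0(J[\ell],A)\]
is injective. Over the locus of curves of compact type, $A$ is relatively ample and this is a map of vector bundles. So it suffices to check the claim on a chain of six elliptic curves. There $A$ is an exterior product of line bundles of degree $24$, and the map is the tensor product of the restriction maps for the six factors. Each of these is injective, since $\ell^2>24$.

Thus $\Phi(\eta^2,\eta)\ne0$ for some $\eta\in J[\ell]$. Take $d$ to be the order of $\eta$.
\end{proof}

\section{Vanishing along the boundary}

Let $V$ be a Kuranishi space of a curve with one node, with boundary $t=0$. Fix a branch of $\eta$ over the complement of the boundary. We say that $\varphi_\ell$ has \emph{logarithmic order at least $f$} on this branch if
\[|\varphi_\ell^{\,\ell}/\varpi^{\ell}|=O(|t|^{\ell f})\]
locally uniformly as $t\to0$. A holomorphic form on $V$ has logarithmic order at least one.

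\subsection{Separating nodes}

\begin{prop}\label{separating}
At a separating node, $\varphi_\ell$ has logarithmic order at least $1$. The order is at least $3$ if the node cuts off an elliptic tail, and at least $10$ if in addition $\eta$ is trivial on the tail.
\end{prop}

\begin{proof}
Here $\eta$ extends to a section of $\J[\ell]$, so the first two claims follow from Proposition \ref{regular}.

For the third, attach a pencil of plane cubics at a base point to a fixed pointed level curve of genus five. This gives a complete curve $\Gamma$ in $\J[\ell]$, and such curves sweep out the boundary divisor in question. The degrees of $\lambda$, $\delta_0$ and $\delta_1$ on $\Gamma$ are $1$, $12$ and $-1$, so $K\cdot\Gamma=-9$. The section $\varphi_\ell^{\,\ell}$ of $\ell K$ is regular along $\Gamma$. If it vanishes to order exactly $n$ along the divisor, then $(\ell K-n\delta_1)\cdot\Gamma\ge0$. Hence $n\ge9\ell$.
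\end{proof}

\subsection{Nonseparating nodes}

For real $x$ put $h(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part.

\begin{prop}\label{nonseparating}
Suppose that the node is nonseparating, and that $\eta$ has holonomy $\ee(a)$ along the vanishing cycle. Then $\varphi_\ell$ has logarithmic order at least
\[f(a)=1-\tfrac32h(a)-\tfrac32h(2a)-\tfrac12h(3a).\]
In particular the order is at least $1/8$.
\end{prop}

\begin{proof}
We first write $\Phi$ as a Jacobi form. Choose a symplectic basis of homology starting with the vanishing cycle. The period matrix is
\[\Omega=\begin{pmatrix}\tau&y^{T}\\ y&\Omega'\end{pmatrix},\]
where $y$ and $\Omega'$ are holomorphic on $V$ and we may take $t=\ee(\tau)$. The space $V\times\CC^6/\Z^6$ uniformizes $\J|_V$.

Choose a line bundle $A$ of degree five on the family, with no sections on any fiber. Then
\[\pair\alpha\beta=d(A\alpha\beta)-d(A\alpha)-d(A\beta)+d(A).\]
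Here $-d(A\alpha)$ is the line bundle of a theta divisor. That divisor is cut out by a translate $\theta$ of Riemann's theta function, also over $t=0$ \cite[Chapter III]{fay}. The quotient $\theta(z+w)\theta(0)/\theta(z)\theta(w)$ therefore determines a frame of $-\pair\alpha\beta$ on $V\times(\CC^6/\Z^6)^2$. Its factor of automorphy under $(z,w)\mapsto(z+\Omega m,w+\Omega n)$ is $\ee(-m^T\Omega n-m^Tw-n^Tz)$.

In the induced frame of $\N$ we have $\Phi=F\varpi$. By Proposition \ref{regular}, the function $F$ is holomorphic on $V\times(\CC^6/\Z^6)^2$ and divisible by $t$. For $m,n\in\Z^6$ it satisfies
\begin{multline}\label{jacobi}
F(z+\Omega m,w+\Omega n)=F(z,w)\cdot\ee\bigl(-2m^T\Omega m-m^T\Omega n-2n^T\Omega n\\
-(4m+n)^Tz-(m+4n)^Tw\bigr).
\end{multline}

The point $\eta$ is represented by $z=\Omega\mathbf a+\mathbf a'$, with $\mathbf a,\mathbf a'\in\frac1\ell\Z^6$. Up to a sign, which does not affect $f$, the first entry of $\mathbf a$ is $a$. In our frames the bilinearity isomorphisms are the identity up to sign, as can be checked along the zero section. The factor of automorphy with $m=\ell\mathbf a$ then shows that the trivialization of $-\ell\pair\eta\eta$ takes the $\ell$th power of the frame to a constant times $\ee(\ell\,\mathbf a^T\Omega\mathbf a)$. So, up to a constant,
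\begin{equation}\label{value}
\varphi_\ell=F(2z,z)\,\ee(12\,\mathbf a^T\Omega\mathbf a)\,\varpi.
\end{equation}

Next we estimate the Fourier coefficients. Write $z=(z_1,z')$ and $w=(w_1,w')$, and expand
\[F=\sum_{r,s\in\Z}c_{r,s}(z',w')\,\ee(rz_1+sw_1).\]
Let $\nu(r,s)\ge1$ be the order of $c_{r,s}$ along $t=0$, and put
\[Q(j,k)=2j^2+jk+2k^2=\tfrac32j^2+\tfrac32k^2+\tfrac12(j+k)^2.\]
Apply \eqref{jacobi} with $m=(j,0,\dots,0)$ and $n=(k,0,\dots,0)$. This gives
\begin{equation}\label{shift}
c_{r+4j+k,\;s+j+4k}(z',w')=t^{\,rj+sk+Q(j,k)}\,c_{r,s}(z'+jy,w'+ky).
\end{equation}
Since the left side is divisible by $t$,
\begin{equation}\label{integers}
\nu(r,s)+rj+sk+Q(j,k)\ge1\qquad\text{for all }(j,k)\in\Z^2.
\end{equation}

The lines on which one of $j$, $k$, $j+k$ is an integer cut the plane into triangles with integral vertices. Write $(2a,a)$ as a convex combination of the vertices of a triangle containing it, and regard the coefficients as probabilities. Each of $j$, $k$ and $j+k$ takes two consecutive integer values on the vertices. Their means are $2a$, $a$ and $3a$, so their variances are $h(2a)$, $h(a)$ and $h(3a)$. The mean of $Q$ is therefore $Q(2a,a)+1-f(a)$. Averaging \eqref{integers} gives
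\begin{equation}\label{average}
\nu(r,s)+2ra+sa+12a^2\ge f(a).
\end{equation}

In \eqref{value} the quantities $z_1-a\tau$ and $z'$ stay bounded as $t\to0$. So the term with index $(r,s)$ is bounded by a constant times $|t|$ raised to the left side of \eqref{average}.

It remains to sum the terms. By \eqref{shift} they fall into $15$ series indexed by $(j,k)\in\Z^2$. In each series the exponent of $|t|$ is $Q(j,k)$ plus an affine linear function of $(j,k)$. The other factors are $O(\exp(M(j^2+k^2)))$ for some constant $M$, because $c_{r,s}/t^{\nu(r,s)}$ is a theta function of $(z',w')$ for the period matrix $\Omega'$. For small $t$ the sum is therefore $O(|t|^{f(a)})$.

The last claim follows from $h\le1/4$.
\end{proof}

\begin{rem}
For $\ell=4$, the virtual class formula of \cite{CEFS} corresponds to the logarithmic order $1-8h(a)$. This equals $-1/2$ at $a=1/4$ and $-1$ at $a=1/2$. Proposition \ref{nonseparating} improves these values to $1/4$ and $1/2$, which are exactly the orders required of a canonical form.
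\end{rem}

\section{Pluricanonical forms}

\subsection{A criterion for extension}

Let $Y$ be a smooth projective model of $\R_{6,\ell}$, and let $D\subset Y$ be a prime divisor. Near a general point of $D$ choose coordinates $x_1,\dots,x_{15}$ in which $D$ is given by $x_1=0$. The complement of $D$ carries a family of smooth level curves.

Let $k$ be minimal such that the family of curves has a stable extension after the base change $x_1=z^k$. Let $C$ be the central fiber, and let $g$ be the classifying map to its Kuranishi space $V$. The rotation $z\mapsto\ee(1/k)z$ induces an automorphism $\sigma$ of $C$, and $g$ is equivariant. By minimality, $\sigma$ has order $k$. For each node $e$ of $C$, the function $g^*t_e$ is a unit times $z^{n_e}$, with $n_e\ge1$.

Write the eigenvalues of $\sigma$ on $H^0(C,\omega_C^2)$ as $\ee(r_j)$ with $0\le r_j<1$, and put
\[\age(\sigma)=\sum r_j.\]
Define $A\ge0$ by requiring that $g^*\varpi$ vanish to order $kA$ along $z=0$, relative to $\frac{dz}{z}\wedge dx_2\wedge\dots\wedge dx_{15}$.

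The sheaf $\Omega_V^1(\log\delta)$ has a frame of eigenvectors. By equivariance, the pullback of the $j$th of them is $z^{kr_j}$ times a logarithmic form. Hence
\begin{equation}\label{agebound}
A\ge\age(\sigma).
\end{equation}
If $C$ is smooth, then $g^*\varpi$ is holomorphic, so we also have $A\ge1/k$.

Now let $S$ be an $m$-canonical form on $\R_{6,\ell}$ such that $|S/\varpi^m|=O(|t_e|^{mf_e})$ at the general point of each divisor $t_e=0$. Extracting $\ell$th roots of the $t_e$ makes $S$ single valued. The Riemann extension theorem then gives $|S/\varpi^m|=O(\prod|t_e|^{mf_e})$ near the origin of $V$. Since $dx_1/x_1=k\,dz/z$, we obtain
\begin{equation}\label{order}
\operatorname{ord}_D S\ge m\,(A+\Sigma-1),\qquad\text{where }\Sigma=\frac1k\sum_e n_ef_e.
\end{equation}

\subsection{Levels dividing twelve}

For $m=1$, any positive order of vanishing at the boundary suffices. This is the familiar mechanism by which Siegel cusp forms extend; compare \cite{FP}.

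\begin{prop}\label{untwisted}
If $\ell$ divides $12$, then $\varphi_\ell$ extends to a holomorphic form on $Y$.
\end{prop}

\begin{proof}
If $C$ is smooth then $A>0$. If $C$ has a node then $\Sigma>0$, by Propositions \ref{separating} and \ref{nonseparating}. In both cases \eqref{order} shows that the integer $\operatorname{ord}_D\varphi_\ell$ is greater than $-1$.
\end{proof}

\begin{thm}\label{pg}
If $\ell$ is divisible by $4$ or $6$, then $\R_{6,\ell}$ has positive geometric genus.
\end{thm}

\begin{proof}
By Propositions \ref{four} and \ref{levels}, we have $\varphi_d\ne0$ for some common divisor $d$ of $\ell$ and $12$. Apply Proposition \ref{untwisted} in level $d$, and pull back.
\end{proof}

\begin{rem}
By Roitman's theorem \cite{roitman}, the Chow group of zero-cycles on $Y$ is infinite-dimensional at these levels.
\end{rem}

\subsection{Odd levels}

For the other levels we need to know which automorphisms have small age. The analysis follows Harris and Mumford \cite[\S1]{HM}, with the logarithmic cotangent space in place of the usual one. We use one of their results: a nontrivial automorphism of a smooth curve of genus at least two has age at least one, unless it is an involution of a curve of genus two or three.

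Let $X$ run over the components of the normalization of $C$, and let $P_X\subset X$ be the set of branches of nodes. As a representation of $\sigma$, the space $H^0(\omega_C^2)$ is the sum of the permutation representation on the nodes and the spaces
\[H_X=H^0(X,\omega_X^2(P_X)).\]
So we may speak of the contribution of nodes and of components to the age.

\begin{prop}\label{junior}
Let $\sigma$ be an automorphism of a stable curve $C$ of genus six with $\age(\sigma)<1$.
\begin{enumerate}
\item Every elliptic tail is preserved by $\sigma$.
\item Let $X$ be a component on which $\sigma^2$ is not the identity. Then $X$ is preserved by $\sigma$, and one of the following holds:
\begin{itemize}
\item $X$ is an elliptic tail, $\sigma$ has order $3$, $4$ or $6$ on it, and it contributes at least $1/3$;
\item $\sigma$ has order $4$ on $X$, and $X$ contributes at least $3/4$.
\end{itemize}
\item If $\sigma$ is an involution of age zero, then it is the identity outside the elliptic tails.
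\end{enumerate}
\end{prop}

\begin{proof}
A set of $j$ cyclically permuted lines contributes at least $(j-1)/2$. So $\sigma$ moves at most two nodes, and if it moves two they contribute $1/2$. In particular the orbits of $\sigma$ on branches have length $1$, $2$ or $4$.

We first consider components that are moved. A fixed node on such a component $X$ joins it to $\sigma X$, and then $\sigma^2X=X$.

Suppose that all components are moved. Then $\bigoplus H_X$ contributes at least a quarter of its dimension, so it has dimension at most three. Hence $C$ has at least $12$ nodes, and so at least $7$ components. On the other hand, normalizing the moved nodes leaves at most three connected pieces, each with at most two components. This is a contradiction.

So if some component is moved, there is a node joining a moved component to a preserved one. This node and its image are the two moved nodes. Each moved component then has $H_X=0$, so it is rational with three branches. All these branches are fixed by $\sigma^2$, so $\sigma^2$ is the identity on $X$. Moreover $X$ has no self-node, since that would be a further moved node. This proves (1), and it proves (2) for moved components.

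Next let $X$ be preserved, with $\sigma$ of order $n\ge3$ on it. By \cite{HM}, $X$ has genus at most one.

If $X$ is rational, then $P_X$ contains an orbit of length $n$. So $n=4$ and two nodes are moved. In a suitable coordinate, the element $dz^2/(z^4-1)$ of $H_X$ has eigenvalue $-1$. The age would then be at least one.

Thus $X$ has genus one. Let $\zeta$ be the eigenvalue on $H^0(\omega_X)$. The eigenvalues on $H_X$ are $\zeta^2$ and the products $\zeta\rho$, where $\rho$ runs over the eigenvalues on $\CC^{P_X}/\CC$. A translation would have $n=4$, and the eigenvalues $\pm i$ would contribute $1$. So $\zeta$ has order $n\in\{3,4,6\}$, and $\zeta^2$ contributes at least $1/3$. If $|P_X|=1$, then $X$ is an elliptic tail. Otherwise there are three cases.
\begin{itemize}
\item If $n=3$, then all of $P_X$ is fixed. The eigenvalues $\zeta^2$ and $\zeta$ contribute $1$.
\item If $n=6$, then $\sigma$ has only one fixed point, so $P_X$ contains an orbit of length two. The eigenvalues $\zeta^2$ and $-\zeta$ contribute $1$.
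\item If $n=4$, then $-1$ and one of $\pm i$ occur, and they contribute at least $3/4$.
\end{itemize}
This proves (2).

Finally, an involution of age zero fixes every node. By the above it preserves every component. If it is nontrivial on $X$, then it acts trivially on $H_X$, so it extends to all deformations of $(X,P_X)$. The genus and the number of marked points must then be $(0,3)$, $(1,1)$, $(0,4)$, $(1,2)$ or $(2,0)$. In the last three cases no marked point is fixed. Two exchanged points are the branches of one node, so in those cases $X$ would be the only component of $C$, which is impossible in genus six. In the first two cases $X$ gives an elliptic tail.
\end{proof}

\begin{prop}\label{odd}
Let $\ell$ be $9$ or a prime at least $5$. Then the pluricanonical form
\[S(C,\eta)=\prod_{j\in(\Z/\ell)^*}\varphi_\ell^{\,\ell}(C,\eta^j)\]
extends holomorphically to $Y$.
\end{prop}

\begin{proof}
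By \eqref{order} we must show that $A+\Sigma\ge1$. If $C$ is smooth, then either $k=1$ or $\age(\sigma)\ge1$, and in both cases $A\ge1$. So assume that $C$ has a node.

We begin with the orders $f_e$. At a separating node we use Proposition \ref{separating}. At a nonseparating node with holonomy $\ee(a_e)$, we take for $f_e$ the mean of $f(ja_e)$ over $j\in(\Z/\ell)^*$. This is $1$ if $a_e=0$.

Suppose that $a_e\ne0$. If $\ell=p$ is prime, the mean of $h(j/p)$ is $(p+1)/6p$, and so
\[f_e=\frac{5p-7}{12p}\ge\frac3{10}.\]
If $\ell=9$, then $f_e$ is $10/27$ or $1/3$, according as $a_e$ has order $9$ or $3$.

We claim that
\begin{equation}\label{ghost}
\sum_en_ef_e\ge1,\qquad\text{that is,}\qquad\Sigma\ge1/k.
\end{equation}
This is clear unless every node is nonseparating and has $a_e\neq0$. In that case orient the dual graph of $C$, and subdivide each edge $e$ into $n_e$ edges. We get a graph $G$ with $\sum n_e$ edges, and $(a_e)$ defines a nonzero $\Q/\Z$-valued function on its edges.

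This function is a flow, because the vanishing cycles around a component of $C$ add up to zero in homology. It also sums to zero around every cycle of $G$. Indeed, the monodromy around $z=0$ is the product of the $n_e$th powers of the Dehn twists in the vanishing cycles. It fixes $\eta$, so the Picard--Lefschetz formula gives the assertion.

The functions with these two properties form a finite group, dual to the quotient of the edge lattice by the lattices of cycles and cuts. Its order is the number of spanning trees of $G$. A graph with at most two edges has at most two spanning trees, and a graph with three edges has at most three. Hence $\sum n_e\ge3$ if $\ell=9$, and $\sum n_e\ge4$ if $\ell$ is a prime at least $5$. This proves \eqref{ghost}.

By \eqref{agebound} we may now assume that $\age(\sigma)<1$. Then $k$ divides $12$ by Proposition \ref{junior}.

Suppose first that $\sigma$ has even order on some elliptic tail. The monodromy around $D$ fixes $\eta$. One of its powers acts on the homology of the corresponding genus one subsurface as minus a unipotent matrix. Since $\ell$ is odd, $\eta$ is trivial on this subsurface. So $\Sigma\ge10/k$ by Proposition \ref{separating}. This suffices if $k\le6$. If $k=12$, then also $A\ge1/3$, and again we are done.

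Suppose finally that $\sigma$ has odd order on every elliptic tail. If $k$ is even, then $\sigma^{k/2}$ acts nontrivially on $H^0(\omega_C^2)$, by Proposition \ref{junior}(3). We go through the values of $k$, using \eqref{ghost} and Proposition \ref{junior}(2).
\begin{itemize}
\item If $k=1$, then $\Sigma\ge1$.
\item If $k=2$, then $A\ge1/2$ and $\Sigma\ge1/2$.
\item If $k=3$, then there is an elliptic tail. Its node has $f_e\ge3$, so $\Sigma\ge1$.
\item If $k=4$, then $A\ge3/4$ and $\Sigma\ge1/4$.
\item If $k=6$, then $\sigma$ has order three on some elliptic tail, so $\Sigma\ge1/2$. There is one eigenvalue of order three and another of even order, so $A\ge1/3+1/6$.
\item If $k=12$, then the age is at least $1/3+3/4$, contrary to our assumption.
\end{itemize}
In every case that occurs, $A+\Sigma\ge1$.
\end{proof}

\begin{thm}\label{main}
For every $\ell\ge4$, the moduli space $\R_{6,\ell}$ has nonnegative Kodaira dimension. In particular it is not uniruled.
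\end{thm}

\begin{proof}
Every $\ell\ge4$ is divisible by $4$, $6$, $9$ or a prime at least $5$. It suffices to treat these levels, and the first two are covered by Theorem \ref{pg}.

So let $\ell$ be $9$ or a prime at least $5$. By Proposition \ref{levels} there is a divisor $d$ of $\ell$ with $\varphi_d\ne0$. If $d$ divides $12$, then Proposition \ref{untwisted} gives a nonzero holomorphic form in level $d$, and hence in level $\ell$.

Otherwise $d=\ell$. Each map $\eta\mapsto\eta^j$ with $j\in(\Z/\ell)^*$ is an automorphism of the irreducible stack $\R_{6,\ell}$. So the form $S$ of Proposition \ref{odd} is nonzero, and it is holomorphic on $Y$.
\end{proof}

\begin{thebibliography}{CEFS13}

\bibitem[ACG11]{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Grundlehren Math. Wiss. 268, Springer, 2011.

\bibitem[BC10]{BC} I.~Bauer and F.~Catanese, \emph{The rationality of certain moduli spaces of curves of genus 3}, in: Cohomological and geometric approaches to rationality problems, Progr. Math. 282, Birkh\"auser, 2010.

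\bibitem[BV10]{BV} I.~Bauer and A.~Verra, \emph{The rationality of the moduli space of genus-4 curves endowed with an order-3 subgroup of their Jacobian}, Michigan Math. J. 59 (2010).

\bibitem[Bru18]{bruns} G.~Bruns, \emph{Twists of Mukai bundles and the geometry of the level 3 modular variety over $\MM_8$}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[CEFS13]{CEFS} A.~Chiodo, D.~Eisenbud, G.~Farkas and F.-O.~Schreyer, \emph{Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\MM_g$}, Invent. Math. 194 (2013).

\bibitem[CF17]{CF} A.~Chiodo and G.~Farkas, \emph{Singularities of the moduli space of level curves}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Del87]{deligne} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, in: Current trends in arithmetical algebraic geometry, Contemp. Math. 67, Amer. Math. Soc., 1987.

\bibitem[Don84]{donagi} R.~Donagi, \emph{The unirationality of $\mathcal A_5$}, Ann. of Math. 119 (1984).

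\bibitem[EZ85]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser, 1985.

\bibitem[FL10]{FL} G.~Farkas and K.~Ludwig, \emph{The Kodaira dimension of the moduli space of Prym varieties}, J. Eur. Math. Soc. 12 (2010).

\bibitem[Fay73]{fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[FP82]{FP} E.~Freitag and K.~Pommerening, \emph{Regul\"are Differentialformen des K\"orpers der Siegelschen Modulfunktionen}, J. Reine Angew. Math. 331 (1982).

\bibitem[HM82]{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).

\bibitem[Roi72]{roitman} A.~A.~Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Sb. 89 (1972).

\end{thebibliography}

\end{document}
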